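\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\re}{\mathrm{Re}\,}
\renewcommand{\labelenumi}{\textup{(\theenumi)}}
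\numberwithin{equation}{section}

\title{Purity and non-vanishing of counting invariants\\ of toric Calabi-Yau $3$-folds in all chambers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider moduli spaces of stable framed modules over the quiver with potential of an arbitrary toric Calabi-Yau $3$-fold, possibly with compact divisors. We prove that in every chamber their vanishing cycle cohomology is even and of Hodge type $(p,p)$, and that the Donaldson-Thomas type invariant is nonzero whenever the moduli space is nonempty. Hence the invariants detect every wall, and the chamber structure is determined by counting pyramid partitions. We also prove the absence of exotic BPS states for these quivers, for all dimension vectors and all generic stability parameters.
\end{abstract}

\section*{Introduction}

This paper is about the chamber structure for Donaldson-Thomas (DT in short) type invariants of a Gorenstein affine toric $3$-fold $X$. Such an $X$ has a noncommutative crepant resolution $A$, given by the quiver with potential $(Q,W)$ of a dimer model. A stability parameter $\zeta$ defines a moduli space $M_\zeta(d,w)$ of stable $A$-modules with dimension vector $d$ and framing $w$. We denote its virtual count by $D_\zeta(d,w)$.

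Nagao and Nakajima \cite{NN} treated the conifold. They found the walls by classifying the stable modules, and showed that the virtual count is the Euler characteristic up to an explicit sign. Their argument for the sign uses that the torus fixed points are isolated in each chamber. Nagao \cite{Na} extended the computation to all toric small resolutions.

When a crepant resolution of $X$ contains a compact divisor, these methods are not available. Already for $X=\C^3/\Z_3$ the stable modules include those of the Kronecker quiver with three arrows, and the walls are dense in an open region. In the cyclic chamber the invariants still count pyramid partitions \cite{Sz,MR}, and the wall-crossing formula transports them to the other chambers. It does not tell us whether these numbers see the geometry. For a general quiver with potential they do not: a nonempty moduli space can have invariant zero (Example~\ref{ex-elliptic}).

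We show that there is no such cancellation in the toric case. For every $X$ we prove the following.
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item In every chamber, the vanishing cycle cohomology $\HH$ of $M_\zeta(d,w)$ is zero in odd degrees and has type $(p,p)$ in degree $2p$. The same holds for the stack of all modules, and for the BPS cohomology of any generic stability parameter (Theorem~\ref{thm-pure}).
\item We have $\pm D_\zeta(d,w)=\chi(M_\zeta(d,w))=\dim\HH$ with an explicit sign. This number is positive if and only if $M_\zeta(d,w)\neq\emptyset$ (Theorem~\ref{thm-main}).
\item A parameter admits a nonzero semistable module if and only if it lies in the support of the numerical scattering diagram. So all walls are determined, order by order, by counting pyramid partitions (Corollary~\ref{cor-walls}).
\end{enumerate}
The assertion on BPS cohomology in (a) is the no exotics conjecture of Gaiotto, Moore and Neitzke \cite{GMN} for these quivers, in the Hodge theoretic form of \cite{CDMMS}.

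The closest earlier work is by Descombes \cite{De1}. He used hyperbolic localization to compute the cohomological invariants of toric quivers in the Grothendieck group, and \S\ref{subsec-fixed} follows his method. A formula in the Grothendieck group does not exclude cancellation between cohomological degrees. For proper critical loci one can exclude it by the purity theorem of \cite{DMSS}, but our critical loci are not proper in general. We pass from the attracting locus to the whole space by controlling the supports of BPS sheaves. This strategy is due to Davison \cite{Da}, who proved purity for tripled quivers, including $\C^3$. The use of a circle action for which the potential has weight one goes back to Behrend, Bryan and Szendr\H{o}i \cite{BBS}. We add to it a weight argument, which gives the non-vanishing in (b). For $\CP^2$, the description of moduli of stable objects by a scattering diagram is due to Bousseau \cite{Bou}.

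Our results fall short of a complete analogue of \cite{NN}. We obtain a finite procedure for the walls in each dimension vector, not a closed list or a product formula. We treat only stability parameters for modules over toric quivers, not all Bridgeland stability conditions. We do not address the attractor conjecture (see \cite{MP}, and \cite{Xi} for toric del Pezzo surfaces).

In \S1 we fix notation and recall the theorems of Davison and Meinhardt. In \S2 we prove the sign formula and the non-vanishing of cohomology for any potential with a cut. Purity is proved in \S3, and the consequences are drawn in \S4.

\section{Moduli spaces and their cohomology}

\subsection{Framed modules}\label{subsec-framed}

We work over $\C$. Let $Q=(Q_0,Q_1)$ be a finite quiver, $W$ a finite linear combination of cycles, and $A=\C Q/(\partial_aW)_{a\in Q_1}$. A {\it cut\/} is a set of arrows such that each cycle in $W$ passes through it exactly once. We assume throughout that a cut exists, and we fix one.

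For $d\in\Z_{\ge0}^{Q_0}$ let $\Rep_d$ be the space of representations of $Q$ and $G_d=\prod_i GL(d_i)$. We put
\[
\fM_d=[\Rep_d/G_d],\qquad \cM_d=\Rep_d/\!/G_d,\qquad f=\operatorname{tr}W.
\]
We write $f$ also for the pull-back of $f$ to any space over $\cM_d$. The critical points of $f$ on $\Rep_d$ are the $A$-modules. Rescaling the arrows in the cut defines the {\it cut action\/} of $\C^*$. The function $f$ has weight $1$ for it, and so $f$ vanishes on its critical locus. We put
\[
|d|=\sum_i d_i,\qquad (d,e)=\sum_i d_ie_i-\sum_{a\colon i\to j}d_ie_j.
\]

For $\theta\in\R^{Q_0}$ the slope of $d\ne0$ is $\theta\cdot d/|d|$. Let $\fM_d^\theta\subset\fM_d$ be the stack of semistable representations of $Q$. Its coarse moduli space $\cM_d^\theta$ is projective over $\cM_d$ \cite{Ki}. We say that $\theta$ is {\it generic\/} if dimension vectors of equal slope are proportional.

Given $w\in\Z_{\ge0}^{Q_0}$, let $\tilde Q$ be the quiver obtained by adding a vertex $\infty$ and $w_i$ arrows $\infty\to i$. A representation of dimension $(d,1)$ is a pair $(E,s)$ of a representation of $Q$ and a collection $s$ of vectors. For $\zeta\in\R^{Q_0}$ we define its stability by the parameter $(\zeta,-\zeta\cdot d)$, as in \cite{NN}. We say that $\zeta$ {\it lies in a chamber\/} for $d$ if $\zeta\cdot e\neq0$ for all $0<e\le d$. Then semistable pairs are stable, and their moduli space
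\[
U_\zeta(d,w)
\]
is smooth of dimension $w\cdot d-(d,d)$, or empty. It is projective over $\cM_d$. The moduli space of stable framed $A$-modules is the critical scheme
\[
M_\zeta(d,w)=\operatorname{Crit}\bigl(f|_{U_\zeta(d,w)}\bigr).
\]
The invariant $D_\zeta(d,w)$ is its Euler characteristic weighted by the Behrend function $\nu$ \cite{Be}.

We will use two special choices. If all $\zeta_i<0$, stability means that $s$ generates $E$. This is the {\it cyclic chamber}. Next, for given $\theta$ and $d$ put
\[
\theta^-_i=\theta_i-\theta\cdot d/|d|-\varepsilon\qquad(0<\varepsilon\ll1).
\]
Then $(E,s)$ is $\theta^-$-stable if and only if $E$ is $\theta$-semistable and $s$ lies in no proper subrepresentation which is zero or has the same slope as $E$. Forgetting $s$ gives a projective morphism $\pi\colon U_{\theta^-}(d,w)\to\cM_d^\theta$.

\subsection{Vanishing cycle cohomology}

Let $\varphi_f$ be the vanishing cycle functor, with values in monodromic mixed Hodge modules as in \cite[\S2]{DM}. It is normalized to be exact for the perverse t-structure and to be the identity when $f=0$. It commutes with proper push-forward.

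For a locally closed subset $S$ of a smooth variety $U$ with a function $f$, we put
\[
\HH(S)=H^*_c\bigl(S,(\varphi_f\Q_U)|_S\bigr).
\]
The stalk of $\varphi_f\Q_U$ at a critical point $x\in f^{-1}(0)$ has Euler characteristic $(-1)^{\dim U}\nu(x)$ \cite{Be}. Hence
\begin{equation}\label{eq-DT}
D_\zeta(d,w)=(-1)^{w\cdot d+(d,d)}\,\chi\bigl(\HH(U_\zeta(d,w))\bigr).
\end{equation}

For a locally closed substack $\mathfrak S\subset\fM_d$, the cohomology $\HH(\mathfrak S)$ is computed by approximation. Let $S_r$ be the inverse image of $\mathfrak S$ in the cyclic moduli space with $w=(r,\dots,r)$. Then for each $i$ we have
\begin{equation}\label{eq-approx}
\HH^i(\mathfrak S)=\HH^{i+2r|d|}(S_r)\otimes\Q(r|d|)\qquad(r\gg0).
\end{equation}

\begin{defn}
Put $\LL=\Q(-1)[-2]$. A graded monodromic mixed Hodge structure is called Tate if it is a direct sum of objects $\LL^k$ with $k\in\Z$.
\end{defn}

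Thus a Tate structure is pure and has no odd part. Direct summands and tensor products of Tate structures are Tate.

\begin{lem}\label{lem-ext}
Let $S'\subset S$ be closed. If $\HH(S')$ and $\HH(S\setminus S')$ are Tate, so is $\HH(S)$.
\end{lem}
\begin{proof}
By the long exact sequence, $\HH^{2k+1}(S)=0$ and $\HH^{2k}(S)$ is an extension of two sums of copies of $\Q(-k)$. It is therefore pure, and pure polarizable objects are semisimple.
\end{proof}

\subsection{Wall-crossing and integrality}

Let $\theta$ be generic. Let $\mathrm{IC}_d$ be the intersection complex of $\cM_d^\theta$, normalized to be $\Q$ in degree $0$ on the stable locus. We put $\mathrm{IC}_d=0$ if $Q$ has no stable representation of dimension $d$. Up to a shift and a twist, the {\it BPS sheaf\/} is
\[
\B_d=\varphi_f\,\mathrm{IC}_d .
\]
The shift $\B_d[1-(d,d)]$ is perverse. It is supported on the locus of polystable $A$-modules.

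We also need a version with supports. Given integer weights $\lambda(a)$ of the arrows, let $\cM_d^+\subset\cM_d$ be the closed subset on which every cycle of negative weight has trace zero. Equivalently, every such cycle acts nilpotently, so the condition defines a Serre subcategory. For any space over $\cM_d$, a superscript $+$ denotes the inverse image of $\cM_d^+$.

We use the following consequences of the cohomological wall-crossing and integrality theorems.

\begin{thm}[\protect{\cite[Theorems A, B and \S4]{DM}, see also \cite{MeR}}]\label{thm-DM}
Let $\theta$ be generic.
\begin{enumerate}
\item $\HH(\fM_d)$ is the direct sum of objects $\LL^{k}\otimes\bigotimes_a\HH(\fM^\theta_{d^a})$ with $k\in\Z$, one for each decomposition $d=d^1+\dots+d^s$ with strictly decreasing slopes. For $s=1$ we have $k=0$.
\item Put $V_d=H_c^*(\cM_d^\theta,\B_d)\otimes H^*_c(B\C^*)$. Then $V_d$ is a direct summand of $\HH(\fM_d^\theta)$. In turn, $\HH(\fM_d^\theta)$ is a direct summand of a finite sum of objects $\LL^k\otimes\bigotimes_aV_{d^a}$, where $k\in\Z$, $\sum_a d^a=d$ and each $d^a$ is proportional to $d$.
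\item Statements \textup{(1)} and \textup{(2)} remain true with a superscript $+$ on all moduli spaces and stacks.
\item Let $d$ run over the dimension vectors on a ray. Then
\[
\bigoplus_{d}\pi_*\varphi_f\Q_{U_{\theta^-}(d,w)}\otimes\LL^{(d,d)/2}\simeq
\Sym\Bigl(\bigoplus_{d\neq0}\B_d\otimes H^*(\CP^{w\cdot d-1})\otimes\LL^{(d,d)/2}\Bigr),
\]
where $\Sym$ is formed with the finite maps on $\bigsqcup_d\cM^\theta_d$ given by direct sum.
\end{enumerate}
\end{thm}

In \cite{DM} these statements are written with half Tate twists. The twists in (2) are integral because $(d,d)-\sum_a(d^a,d^a)$ is even for proportional $d^a$. We will use (4) only when $(d,d)$ is even.

\section{Potentials with a cut}

The results of this section do not use a toric structure.

\subsection{Cohomology of a half space}

Let $\cM$ be an affine variety with a $\C^*$-action whose coordinate ring has non-negative weights. Let $f$ be a function of weight $1$ on $\cM$. For a space $S$ over $\cM$ we put $S_{\ge0}=\{x\in S\mid \re f(x)\ge0\}$.

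\begin{lem}\label{lem-half}
For a $\C^*$-equivariant constructible complex $F$ on $\cM$ we have an isomorphism of graded vector spaces
\[
H_c^*(\cM,\varphi_fF)\simeq H^*_c(\cM_{\ge0},F).
\]
\end{lem}
\begin{proof}
Taking an equivariant closed embedding, we may assume that $\cM=\C^a\times\C^b$, with weight $0$ on the first factor and positive weights on the second. Let $p\colon\cM\to\C^a$ be the projection and $\iota$ its zero section. Let $i\colon f^{-1}(0)\to\cM$ be the inclusion.

We have $\varphi_fF\simeq i^*R\Gamma_{\cM_{\ge0}}F$ \cite[Exercise VIII.13]{KS}. As $\varphi_f$ commutes with Verdier duality, it follows that $\varphi_fF\simeq i^!G$, where $G$ is the extension by zero of $F|_{\cM_{\ge0}}$.

For any $\R_{>0}$-conic complex $G'$ on $\cM$ we have $p_!G'\simeq\iota^!G'$. This is \cite[Proposition 3.7.5]{KS}, after a radial homeomorphism in each coordinate which makes all positive weights equal to $1$. Both $G$ and $i_*i^!G$ are conic. They have the same $\iota^!$, since $\iota$ factors through $i$. Hence they have the same cohomology with compact support.
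\end{proof}

For a variety $S$ with an equivariant map to $\cM$, we put
\[
\KK(S)=H^*\bigl(\varphi_t\,f_!\Q_S\bigr),
\]
where $t$ is the coordinate on $\C$. This is a graded monodromic mixed Hodge structure, and it has the following properties.
\begin{itemize}
\item An invariant closed subset $S'\subset S$ gives a long exact sequence
\[
\cdots\to\KK^{i-1}(S')\to\KK^i(S\setminus S')\to\KK^i(S)\to\KK^i(S')\to\cdots.
\]
\item If $f=0$ on $S$, then $\KK(S)=H_c^*(S)$.
\item As a vector space, $\KK(S)\simeq H^*_c(S_{\ge0})$.
\end{itemize}
The last property is Lemma~\ref{lem-half} for the complex $f_!\Q_S$ on $\C$.

\subsection{Non-vanishing}

\begin{thm}\label{thm-nonvanishing}
Let $U$ be a smooth variety with a $\C^*$-action and an equivariant projective morphism to $\cM$. Let $M\subset U$ be the critical locus of $f$. Then
\begin{enumerate}
\item $\chi(\HH(U))=\chi(M)$, and
\item $\HH(U)\neq0$ if $M\neq\emptyset$.
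\end{enumerate}
\end{thm}
\begin{proof}
Lemma~\ref{lem-half} for the push-forward of $\Q_U$ gives $\HH(U)\simeq H_c^*(U_{\ge0})\simeq\KK(U)$ as graded vector spaces. So we may work with $\KK(U)$.

Every point $x\in U$ has a limit $\lim_{t\to0}t\cdot x$. Embed $U$ equivariantly in $\cM\times\CP^N$ and pull back the Bia\l ynicki-Birula filtration of $\CP^N$. We get invariant closed subsets
\[
\emptyset=U_0\subset U_1\subset\dots\subset U_m=U
\]
such that $S_j=U_j\setminus U_{j-1}$ is the attracting set of a union $F_j$ of components of the fixed locus. The fiber of the limit map $S_j\to F_j$ over $x$ is equivariantly isomorphic to the positive weight part of $T_xU$ \cite{BB}.

Since $f$ has weight $1$, its restriction to this fiber is a linear form. The differential $df_x$ vanishes on all weight spaces other than that of weight $1$. So this linear form is zero if and only if $x\in M$.

Let $Z_j\subset S_j$ be the inverse image of $M\cap F_j$. Then $f=0$ on $Z_j$. The fibers of $(S_j\setminus Z_j)_{\ge0}\to F_j\setminus M$ are closed half spaces, which have no cohomology with compact support. Hence $\KK(S_j\setminus Z_j)=0$, and restriction gives an isomorphism of mixed Hodge structures
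\begin{equation}\label{eq-stratum}
\KK(S_j)\simeq H^*_c(Z_j).
\end{equation}
Therefore $\chi(\KK(U))=\sum_j\chi(M\cap F_j)=\chi(M^{\C^*})=\chi(M)$. This proves (1).

By \eqref{eq-stratum} and induction on $j$, the weights of $\KK^i(U_j)$ are at most $i$. Suppose $M\neq\emptyset$. As $M$ is closed and invariant, it contains a fixed point. Take the largest $j$ with $Z_j\neq\emptyset$, so that $\KK(U)=\KK(U_j)$. Put $i=2\dim Z_j$ and consider the exact sequence
\[
\KK^{i-1}(U_{j-1})\to H^i_c(Z_j)\to\KK^i(U_j).
\]
The middle term is nonzero and pure of weight $i$. The first term has weights less than $i$, so the first map is zero. Hence $\KK^i(U_j)\ne0$.
\end{proof}

\begin{cor}\label{cor-sign}
For any quiver with potential which has a cut, and any $\zeta$ lying in a chamber for $d$, we have
\[
D_\zeta(d,w)=(-1)^{w\cdot d+(d,d)}\,\chi(M_\zeta(d,w)).
\]
Moreover $\HH(U_\zeta(d,w))\neq0$ if and only if $M_\zeta(d,w)\neq\emptyset$.
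\end{cor}
\begin{proof}
The coordinate ring of $\cM_d$ has non-negative weights for the cut action. Apply Theorem~\ref{thm-nonvanishing} and \eqref{eq-DT}.
\end{proof}

\begin{ex}
For the conifold with $w=(1,0)$ we have $w\cdot d+(d,d)=d_0+d_0^2+d_1^2-4d_0d_1$. The sign is $(-1)^{d_1}$, as in \cite{NN}.
\end{ex}

\begin{ex}\label{ex-elliptic}
Let $Q$ be an oriented triangle with three arrows on each side, and let $W$ be a general cubic potential. Any side is a cut. For $d=(1,1,1)$ and one framing vector, the cyclic moduli space $U_\zeta$ is the total space of $\OO(-1,-1)^{\oplus3}$ on $\CP^2\times\CP^2$. The critical locus is the intersection of three general divisors of degree $(1,1)$ in the zero section. This is an elliptic curve, and $D_\zeta=0$. So a cut alone does not give the non-vanishing of the numerical invariant.
\end{ex}

\section{Purity for toric Calabi-Yau $3$-folds}

\subsection{Toric quivers}

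Let $X=\operatorname{Spec}R$ be the affine toric $3$-fold defined by the cone over a lattice polygon. Let $\Lambda$ be its character lattice and $0\in X$ the torus fixed point. Let $\kappa\in\Lambda$ be the primitive character which takes the value $1$ on the polygon, and $z\in R$ the corresponding monomial.

From now on $(Q,W)$ is the quiver with potential of a consistent dimer model for this polygon. Such a dimer model exists for every polygon \cite{IU2}. We put $\delta=(1,\dots,1)$. We use the following known properties \cite{Bro,Boc,IU1,IU2}.
\begin{enumerate}
\item[(T1)] We have $A\simeq\End_R(\bigoplus_iL_i)$ for $\Lambda$-graded reflexive $R$-modules $L_i$ of rank one. The arrows are homogeneous, and every cycle in $W$ has weight $\kappa$. Every nontrivial cycle is a nonconstant monomial in $e_iAe_i=R$. In particular, the weight spaces of $e_jAe_i$ have dimension at most one, and $z$ acts injectively on $A$.
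\item[(T2)] There is a cut, given by a perfect matching. The number $|Q_1|-|Q_0|$ of nodes of the dimer model is therefore even. So $(\delta,\delta)$ is even.
\item[(T3)] For generic $\theta$, the moduli space $Y$ of $\theta$-stable $A$-modules of dimension $\delta$ is a projective toric crepant resolution of $X$. The tautological line bundles $\T_i$ span $K_0(Y)$. The functor $R\Gamma(\bigoplus_i\T_i\otimes-)$ is an $R$-linear equivalence from $D^b(\mathrm{Coh}\,Y)$ to the bounded derived category of finitely generated $A$-modules. It sends $\OO_y$ to the stable module $y$.
\end{enumerate}

For a finite dimensional $A$-module $E$, let $\tilde E$ be the corresponding complex on $Y$. Then $\dim E_i=\chi(\T_i\otimes\tilde E)$. By (T3), for each line bundle $L$ on $Y$ the number $\chi(L\otimes\tilde E)$ is a linear function of the dimension vector of $E$.

\subsection{Fixed points and attracting sets}\label{subsec-fixed}

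Fix $d$. Let $\lambda$ be a cocharacter with $\langle\kappa,\lambda\rangle=0$. It assigns an integer weight to each arrow, and the resulting $\C^*$-action preserves $f$. We say that $\lambda$ is {\it general for $d$\/} if
\begin{enumerate}
\item[(i)] its only fixed point in $X$ is $0$, and
\item[(ii)] two paths of length less than $|d|$ have the same $\lambda$-weight only if their $\Lambda$-weights are congruent modulo $\Z\kappa$.
\end{enumerate}
These conditions exclude finitely many lines in the plane $\kappa^\perp$.

Let $U$ be a cyclic moduli space of dimension vector $d$ with framing vectors $s_1,\dots,s_l$, and let $M\subset U$ be the critical locus. Let $\C^*$ act on $U$ with weights $\lambda$ on the arrows and weights $c_1,\dots,c_l$ on the framing vectors. We take the differences of the $c_k$ larger than all differences of $\lambda$-weights of paths of length less than $|d|$. The next lemma is the argument of \cite{Sz,MR}.

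\begin{lem}\label{lem-finite}
If $\lambda$ is general for $d$, this action has finitely many fixed points in $M$.
\end{lem}
\begin{proof}
Let $(E,s)\in M$ be fixed. As the pair has no automorphisms, $E$ has a grading for which $s_k$ has degree $c_k$ and each arrow has degree equal to its $\lambda$-weight. The support of $E$ in $X$ is finite and invariant, so it is $\{0\}$ by (i). Hence all nontrivial cycles act nilpotently. Thus $E$ is a nilpotent representation, and paths of length $|d|$ act by zero.

Let $J$ be the arrow ideal and $i_k$ the vertex of $s_k$. Then $E$ is a graded quotient of
\[
P=\bigoplus_k(A/J^{|d|})e_{i_k},
\]
where the $k$-th generator has degree $c_k$. Consider a nonzero piece of $P$ of given vertex and given degree. It lies in a single summand by the choice of the $c_k$. By (ii) and (T1), it is spanned by the elements $z^jp$ $(j\geq0)$ for a single path $p$. So it is isomorphic to $\C[z]/(z^a)$ for some $a$, and it has finitely many $\C[z]$-submodules. The kernel of $P\to E$ is a direct sum of such submodules, so there are finitely many choices for it.
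\end{proof}

\begin{prop}\label{prop-attracting}
If $\lambda$ is general for $d$, then $\HH(\fM_d^+)$ is Tate.
\end{prop}
\begin{proof}
By \eqref{eq-approx} it is enough to show that $\HH(U^+)$ is Tate.

The coordinate ring of $\cM_d$ is generated by traces of cycles. So $\cM_d^+$ is the set of points which have a limit as $t\to0$. Since $U\to\cM_d$ is projective, the same description holds for $U^+$. As in the proof of Theorem~\ref{thm-nonvanishing}, $U^+$ is filtered by the attracting sets $S$ of the components $F$ of the fixed locus. By Lemma~\ref{lem-ext} it suffices to treat one such $S$.

The function $f$ is invariant, so hyperbolic localization commutes with $\varphi_f$. This is proved in \cite{Ri}; see \cite{De1,De2} for monodromic mixed Hodge modules. The map $S\to F$ is an affine bundle, say of rank $\rho$. We obtain
\begin{equation}\label{eq-hyp}
\HH(S)\simeq H^*_c(F,\varphi_{g}\Q_F)\otimes\LL^\rho,\qquad g=f|_F.
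\end{equation}
The critical locus of $g$ is $M\cap F$, which is finite by Lemma~\ref{lem-finite}.

Let $x\in M\cap F$ and $n=\dim F$. If $n=0$, the point $x$ contributes $\Q$ to $H^*_c(F,\varphi_g\Q_F)$. Assume $n>0$. The cut action commutes with the action above. So it preserves $F$ and fixes $x$. As $g$ has weight $1$ for the cut action, the unit circle trivializes the Milnor fibration of $g$ at $x$, and the monodromy is the identity. By A'Campo's theorem \cite{AC}, the Lefschetz number of the monodromy at a critical point is zero. Hence
\[
1+(-1)^{n-1}\mu=0,
\]
where $\mu$ is the Milnor number. Thus $\mu=1$ and $n$ is even. So $g$ is locally a nondegenerate quadratic form in an even number of variables, and $x$ contributes $\LL^{n/2}$. The claim follows from \eqref{eq-hyp}.
\end{proof}

\subsection{Supports of semistable modules}

Fix a generic $\theta$, and let $Y$ be as in (T3).

\begin{lem}\label{lem-support}
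Suppose $d\notin\Z\delta$. There is a one dimensional torus orbit $O\subset X$ such that every $\theta$-semistable $A$-module of dimension $d$ is supported on $\overline O=O\cup\{0\}$.
\end{lem}
\begin{proof}
A module is the direct sum of its parts supported at single points of $X$. If it is semistable of dimension $d$, the dimension vector of each nonzero part is a positive multiple of $d$. So let $E$ be a module supported at a point $x\ne0$, with dimension vector a positive multiple of $d$. We show that $x$ lies on a one dimensional orbit which depends only on $d$.

The complex $\tilde E$ is supported on the fiber of $Y\to X$ over $x$. This fiber is not a point, since otherwise the dimension vector would lie in $\Z\delta$. So $x$ lies on a one dimensional orbit $O$, along which $X$ has a transversal singularity of type $A_k$. The fiber is a chain of curves $C_1,\dots,C_k$. Let $D_1,\dots,D_k$ be the exceptional divisors with image $\overline O$. The matrix $(D_a\cdot C_b)$ is minus the Cartan matrix.

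In the Grothendieck group of the fiber, write $[\tilde E]=\sum_bm_b[\OO_{C_b}]+m[\OO_y]$. Some $m_b$ is nonzero because $d\notin\Z\delta$. Hence for some $a$ we have
\[
\chi(\OO(D_a)\otimes\tilde E)-\chi(\tilde E)=\sum_bm_b\,D_a\cdot C_b\neq0.
\]
The left hand side is a linear function of the dimension vector, so this function is nonzero on $d$. It vanishes on every module supported away from $\overline O$. Thus no other orbit can occur. If there is no such $E$, any one dimensional orbit will do.
\end{proof}

\begin{lem}\label{lem-points}
The $\theta$-semistable $A$-modules of dimension $n\delta$ correspond to the sheaves of length $n$ on $Y$. If $w$ consists of a single framing vector, then $M_{\theta^-}(n\delta,w)\simeq\Hilb^n(Y)$ as schemes.
\end{lem}
\begin{proof}
For the first claim it suffices to show that a stable module $E$ of dimension $n\delta$ $(n\ge1)$ is a point of $Y$. Suppose that it is not. Then there are no nonzero homomorphisms in either direction between $E$ and any $y\in Y$. By Serre duality on $Y$, we get $\Ext^i(\OO_y,\tilde E)=0$ unless $i=1,2$.

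So $\tilde E$ is locally a two term complex of free modules. It is generically exact, since its support is compact. Hence $\tilde E$ is a shift of a nonzero sheaf whose support is a compact surface. For an ample $L$, the number $\chi(L^k\otimes\tilde E)$ is then a polynomial of degree $2$ in $k$. But this number depends only on the dimension vector, so it equals $n\chi(L^k\otimes\OO_y)=n$. This is a contradiction.

The equivalence in (T3) is given by a tilting bundle and commutes with base change, so the correspondence holds for flat families. A framing vector at the vertex $i$ is a section of $\T_i\otimes\tilde E$. By the description of $\theta^-$-stability in \S\ref{subsec-framed}, the pair is stable if and only if this section generates. The second claim follows.
\end{proof}

Let $\Delta\colon Y\to\cM^\theta_{n\delta}$ be the map $y\mapsto y^{\oplus n}$. It is finite and injective. The following statement is known for $\C^3$ \cite{Da}; compare \cite{BBS,MP} for motivic classes. We deduce it from the numerical invariants.

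\begin{prop}\label{prop-D0}
We have $\B_{n\delta}\simeq\Delta_*\Q_Y\otimes V$ for a one dimensional graded monodromic Hodge structure $V$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem-points}, $\B_{n\delta}$ is supported on the set of $0$-cycles of degree $n$ on $Y$. Let $b_n$ be the function given by the Euler characteristics of its stalks. We take Euler characteristics of stalks in Theorem~\ref{thm-DM}(4), with a single framing vector. The twists produce no signs by (T2).

The dimension of $U_{\theta^-}(n\delta,w)$ has the parity of $n$. So at a cycle $\sum_an_ay_a$ with distinct $y_a$, the left hand side gives $(-1)^n$ times the $\nu$-weighted Euler characteristic of the fiber of the Hilbert-Chow morphism. By \cite[\S4]{BF} this is $\prod_a\mathrm{pl}(n_a)$, where
\[
\sum_{n\geq0}\mathrm{pl}(n)t^n=\prod_{m\ge1}(1-t^m)^{-m}.
\]
The right hand side gives $nb_n$ plus an expression in $b_1,\dots,b_{n-1}$. So the identity determines the $b_n$ recursively. By the product formula above, it is satisfied when each $b_n$ is the characteristic function of $\Delta(Y)$. Hence $b_n=\mathbf 1_{\Delta(Y)}$.

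The characteristic cycle of a perverse sheaf is determined by the Euler characteristics of its stalks, and the support of this cycle is the whole singular support (see \cite[Chapters IX, X]{KS}). We apply this to the perverse shift of $\B_{n\delta}$, after embedding $\cM^\theta_{n\delta}$ in a smooth variety. It follows that $\B_{n\delta}$ is supported on $\Delta(Y)$. So it is the push-forward of a shifted perverse sheaf on $Y$, whose characteristic cycle is the zero section with multiplicity one. This sheaf is a shifted local system of rank one.

The smooth toric variety $Y$ has a fixed point, so it is simply connected. Hence the local system is trivial. By the theorem of the fixed part, the Hodge structure on it is constant.
\end{proof}

\subsection{Proof of purity}

\begin{thm}\label{thm-pure}
Let $(Q,W)$ be the quiver with potential of a consistent dimer model. For every $d$ the following are Tate:
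\begin{enumerate}
\item $H_c^*(\cM^\theta_d,\B_d)$ and $\HH(\fM_d^\theta)$, for every generic $\theta$;
\item $\HH(\fM_d)$;
\item $\HH(U_\zeta(d,w))$, for every $w$ and every $\zeta$ lying in a chamber for $d$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\lambda$ be general for $d$. By Theorem~\ref{thm-DM}(1)--(3) and Proposition~\ref{prop-attracting},
\begin{equation}\label{eq-plus}
H_c^*(\cM_d^{\theta,+},\B_d)\ \text{is Tate.}
\end{equation}

Suppose $d\notin\Z\delta$, and take $O$ as in Lemma~\ref{lem-support}. The monomials of $R$ which do not vanish on $O$ are the powers of a single monomial. Its $\lambda$-weight is nonzero by (i). Replacing $\lambda$ by $-\lambda$ if necessary, we may assume that it is positive. Then every cycle of negative weight vanishes on $\overline O$, and so acts nilpotently on every semistable $A$-module of dimension $d$. Thus $\B_d$ is supported on $\cM_d^{\theta,+}$, and $H_c^*(\cM_d^\theta,\B_d)$ is Tate by \eqref{eq-plus}.

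Suppose $d=n\delta$. By Proposition~\ref{prop-D0} and \eqref{eq-plus}, $H_c^*(Y^+)\otimes V$ is Tate. The set $Y^+$ contains the torus fixed points, so its top cohomology with compact support is a nonzero Tate structure. Hence $V$ is a power of $\LL$. On the other hand, a general cocharacter in the interior of the cone of $X$ gives a paving of $Y$ by affine spaces. So $H_c^*(\cM_d^\theta,\B_d)=H^*_c(Y)\otimes V$ is Tate.

This proves the first assertion for all $d$. Theorem~\ref{thm-DM}(2) now shows that $\HH(\fM_d^\theta)$ is Tate, and Theorem~\ref{thm-DM}(1) gives (2).

For (3) we apply Theorem~\ref{thm-DM}(1) to $(\tilde Q,W)$ and the dimension vector $(d,1)$. Since $\zeta$ lies in a chamber, we can perturb $(\zeta,-\zeta\cdot d)$ to a generic parameter without changing the semistable locus. The stack of semistable representations is $U_\zeta(d,w)\times B\C^*$. The stack of all representations is a vector bundle of rank $w\cdot d$ over $\fM_d\times B\C^*$, and $f$ is pulled back from $\fM_d$. Hence $\HH(U_\zeta(d,w))\otimes H_c^*(B\C^*)$ is a direct summand of
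\[
\HH(\fM_d)\otimes\LL^{w\cdot d}\otimes H_c^*(B\C^*),
\]
which is Tate by (2).
\end{proof}

\section{Counting invariants and walls}

We keep the assumption that $(Q,W)$ comes from a consistent dimer model.

\subsection{Positivity of the invariants}

\begin{thm}\label{thm-main}
For every $d$, $w$ and every $\zeta$ lying in a chamber for $d$, we have
\[
(-1)^{w\cdot d+(d,d)}D_\zeta(d,w)=\chi(M_\zeta(d,w))=\dim\HH(U_\zeta(d,w)).
\]
This number is positive if and only if $M_\zeta(d,w)\neq\emptyset$.
\end{thm}
\begin{proof}
By Theorem~\ref{thm-pure}(3), $\HH(U_\zeta(d,w))$ has no odd part, so its Euler characteristic is its dimension. Now apply \eqref{eq-DT} and Corollary~\ref{cor-sign}.
\end{proof}

Without framing we get the following form of the positivity predicted in \cite{GMN}. The hard Lefschetz argument is the standard one (compare \cite{DMSS}).

\begin{cor}
Let $\theta$ be generic, and suppose that all $\theta$-semistable $A$-modules of dimension $d$ are supported at $0\in X$. Then the refined BPS invariant
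\[
\sum_i\dim H^{i}\bigl(\cM^\theta_d,\B_d[1-(d,d)]\bigr)\,y^i
\]
is the character of a representation of $SL_2$. All its weights have the parity of $1-(d,d)$, and only Hodge classes of type $(p,p)$ contribute.
\end{cor}
\begin{proof}
Let $q\colon\cM_d^\theta\to\cM_d$ be the projective morphism. The complex $q_*\mathrm{IC}_d[1-(d,d)]$ satisfies the relative hard Lefschetz theorem. Apply the exact functor $\varphi_f$. The result is supported at one point, so its perverse cohomology is the cohomology in the statement. This gives the first claim. The others follow from Theorem~\ref{thm-pure}(1), as the support of $\B_d$ is compact.
\end{proof}

\subsection{Determination of walls}

For any $\theta\in\R^{Q_0}$, not necessarily generic, we put
\[
\mathcal Z_{\theta,w}(\mathbf q)=1+\sum_{d\neq0,\ \theta\cdot d=0}\chi(M_{\theta^-}(d,w))\,\mathbf q^d .
\]
For $\theta=0$ and a single framing vector at $i$, this series counts the pyramid partitions based at $i$, that is, the finite order ideals in the poset of paths from $i$ in $A$ \cite{MR}. We denote it by $\mathcal Z_i(\mathbf q)$.

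Bridgeland \cite[\S\S10, 11]{Br} attaches to $(Q,W)$ a consistent scattering diagram $\mathfrak D$ in $\R^{Q_0}$. Its automorphism at a general point $\theta$ of a hyperplane $d^\perp$ is determined by
\[
x^w\mapsto x^w\,\mathcal Z_{\theta,w}(\mathbf q).
\]
Its total automorphism, between the positive and the negative chamber, is determined by $x_i\mapsto x_i\mathcal Z_i(\mathbf q)$. A consistent diagram is recovered from its total automorphism by a finite computation in each order \cite[\S3]{Br}. By the support of $\mathfrak D$ we mean the union, over all finite orders, of the closed cones on which its truncation has a nontrivial automorphism.

\begin{cor}\label{cor-walls}
\begin{enumerate}
\item Let $\theta\cdot d=0$ and $w\ge d$. A $\theta$-semistable $A$-module of dimension $d$ exists if and only if the coefficient of $\mathbf q^d$ in $\mathcal Z_{\theta,w}$ is nonzero.
\item The support of $\mathfrak D$ is the set of $\theta$ which admit a nonzero $\theta$-semistable $A$-module of slope $0$. In particular, this set is determined by the series $\mathcal Z_i$ and the form $(d,e)-(e,d)$.
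\end{enumerate}
\end{cor}
\begin{proof}
If $w\ge d$, every module of dimension $d$ has a framing which spans it. So a semistable module exists if and only if $M_{\theta^-}(d,w)\neq\emptyset$. Now (1) follows from Theorem~\ref{thm-main}.

Suppose that $\theta$ admits a nonzero semistable module of slope $0$. Let $E$ be one of its Jordan-H\"older factors, of dimension $d$. Then $E$ is stable for all parameters in a neighborhood of $\theta$ in $d^\perp$. By (1), the automorphism of $\mathfrak D$ is nontrivial in order at most $|d|$ at the general points of this neighborhood. Hence $\theta$ lies in the support.

Conversely, a nontrivial automorphism in a given order requires a nonzero semistable module whose dimension is at most that order. The existence of such a module is a closed condition on $\theta$.
\end{proof}

\end{document}
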